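# Crystals for all Coxeter groups: existence, self-duality and inflation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Joseph attached a crystal to the dihedral Cartan matrix with off-diagonal entries $-2\cos(\pi/(2n+1))$ and identified it with $B(\infty)$ of type $A_{2n}$. We determine all real Cartan matrices for which Kashiwara's construction works. They are exactly the Cartan matrices of Coxeter groups, finite or infinite, symmetrizable or not. For periodic sequences, we show that the defining inequalities of the crystal are indexed by shorter elements of the crystal of the transposed matrix. Consequently, nonnegative matrices that intertwine Cartan matrices map crystals into crystals. This gives an inflation symmetry of Joseph's crystals. It also proves Kanakubo's conjecture on polyhedral realizations and the Belkale–Kumar conjecture on tensor invariants and diagram automorphisms.

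## 1. Introduction

### 1.1. The construction

A *real Cartan matrix* is a real matrix $A=(a_{ij})_{i,j\in I}$, with $I$ finite, such that $a_{ii}=2$, $a_{ij}\le0$ for $i\ne j$, and $a_{ij}=0$ if and only if $a_{ji}=0$. Our convention is $a_{ij}=\alpha_i^\vee(\alpha_j)$. We say that $A$ is *of Coxeter type* if
$$a_{ij}a_{ji}\in\{4\cos^2(\pi/m): m=2,3,\dots\}\cup[4,\infty)\qquad(i\ne j).$$
This is Vinberg's condition [V]. It holds for every generalized Cartan matrix, and for the matrix $(-2\cos(\pi/m_{ij}))$ of every Coxeter system of finite rank.

Let $J=(i_1,i_2,\dots)$ be a sequence containing every element of $I$ infinitely often. We call $i_k$ the *type* of position $k$. Let $X_J$ be the space of finitely supported real sequences $x=(x_k)_{k\ge1}$, and put
$$r_k(x)=x_k+\sum_{l>k}a_{i_ki_l}x_l,\qquad \varepsilon_i(x)=\max_{i_k=i}r_k(x)\ge0,\qquad |x|_i=\sum_{i_k=i}x_k .$$
The operators $f_i^t$ (for $t\ge0$) and $e_i^t$ (for $0\le t\le\varepsilon_i(x)$) change only coordinates of type $i$. With $k,l$ running over positions of type $i$, and $a^+=\max(a,0)$, they are defined by
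$$\begin{aligned}
&f_i^t\text{ adds a total of }\big(t-\varepsilon_i(x)+\max_{l\le k}r_l(x)\big)^+\text{ to the positions}\le k,\\
&e_i^t\text{ removes a total of }\big(t-\varepsilon_i(x)+\max_{l\ge k}r_l(x)\big)^+\text{ from the positions}\ge k.
\end{aligned}\tag{1}$$
For integer data and $t=1$ these are Kashiwara's operators. Put $E_ix=e_i^{\varepsilon_i(x)}x$.

Let $B_J=B_J(A)$ be the set of elements obtained from $0$ by applying operators $f_i^t$. Its elements are nonnegative. It is *upper normal* if it is stable under all the $e_i^t$.

For $\lambda\in\mathbb R_{\ge0}^I$ put $\varphi_i^\lambda(x)=\varepsilon_i(x)+\lambda_i-(A|x|)_i$. Let $B_J(\lambda)$ be the set obtained from $0$ by steps $x\mapsto f_i^tx$ with $0\le t\le\varphi^\lambda_i(x)$.

### 1.2. Previous results

For generalized Cartan matrices and integer parameters, $B_J$ is upper normal and independent of $J$. This is due to Kashiwara [K2]; see [J, 1.6] for the non-symmetrizable case.

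Joseph treats $I_2(2n+1)$ by computing $r_k$ in a ring with a distinguished basis and applying Kashiwara's rule to each coordinate. His main theorem [J, 7.7] identifies the result with $B(\infty)$ of type $A_{2n}$. He obtains explicit inequalities for $n=2$. He asks for an explicit description of $B_J$ in general, and for an extension to other reflection groups [J, 1.7, 1.16].

The underlying unfolding is known for $H_4$ [Lu] and, through fusion rings, for all Coxeter systems; see [H]. With it, the literal analogue of Joseph's theorem is immediate (§5), and we do not count that as new.

Biane, Bougerol and O'Connell [BBO] constructed continuous crystals and their string cones for *finite* Coxeter groups, with explicit inequalities in the dihedral case. They proved that a closed family of normal highest weight crystals is unique if it exists. They left the extension to infinite Coxeter groups open.

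For finite Weyl groups, inequalities for $B_J$ are given by the trails of Berenstein and Zelevinsky [BZ]. For Kac–Moody algebras, the method of Nakashima and Zelevinsky [NZ] requires a positivity assumption. Kanakubo [Kan, Conjecture 4.1] conjectured a description for adapted sequences. He proved it in rank two and in classical finite and classical affine types.

Belkale and Kumar conjectured that restricting highest weights to the fixed subgroup of a diagram automorphism preserves the existence of tensor invariants ([BK, Conjecture 29], in the form [Ku, Conjecture 10.10]). They proved this for $SL(n)$. Lee proved it for $G_2\subset\mathrm{Spin}(8)$; see [Ku]. Related results for invariant weights are in [HS].

### 1.3. New results

A *colouring* is a decomposition $I=I_1\sqcup\dots\sqcup I_p$ such that $a_{ij}=0$ for distinct $i,j$ of the same colour. Extend it by $I_{k+p}=I_k$ for $k\in\mathbb Z$. The associated *periodic sequence* lists $I_1,I_2,I_3,\dots$ in turn. The sequences in Joseph's theorem are of this kind, with $p=2$.

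**Theorem A (existence).** *Let $A$ be a real Cartan matrix.*

1. *If $A$ is of Coxeter type, then for every $J$ the crystal $B_J$ is upper normal and, up to isomorphism, independent of $J$. Its elements supported in $[1,N]$ form a convex polyhedral cone.*
2. *In that case the $B_J(\lambda)$ form a closed family of normal highest weight continuous crystals in the sense of [BBO]. In particular, $0\otimes0$ generates a copy of $B_J(\lambda+\mu)$ in $B_J(\lambda)\otimes B_J(\mu)$.*
3. *If $A$ is not of Coxeter type, then $B_J$ is not upper normal for any periodic $J$.*

For a periodic sequence we group the coordinates by *levels*, writing $x=(x_k)_{k\in\mathbb Z}$ with $x_k\in\mathbb R^{I_k}$. Let $A_{kl}$ be the $I_k\times I_l$ block of $A$, and put
$$y_k(x)=r_k(x)-r_{k+p}(x)=x_k+x_{k+p}+\sum_{k<l<k+p}A_{kl}x_l\ \in\mathbb R^{I_k}.$$
Let $\mathcal C_a$ be the crystal of the sequence $I_a,I_{a+1},\dots$, extended by zero on the levels below $a$. Thus $B_J=\mathcal C_1$. A superscript $\vee$ refers to the transposed matrix $A^T$. Put
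$$\mathcal K_k=\{u\in\mathcal C^\vee_{k-p+1}: u_l=0\text{ for }l<k\},\qquad L_k(u,x)=u_k\cdot x_k-\sum_{l\ge k}u_l\cdot y_l(x).$$

**Theorem B (self-duality).** *Let $A$ be of Coxeter type and $J$ periodic. An element $x$ supported on the levels $[1,N]$ lies in $B_J$ if and only if $x\ge0$ and*
$$L_k(u,x)\ge0\quad\text{for all }k\ge1\text{ and all }u\in\mathcal K_k\text{ supported on }[k,N-p].$$

The elements $u$ here form a face of a cone for $A^T$ on $N-k<N$ levels, and it suffices to test its extreme rays. So Theorem B is a finite recursion, in the spirit of Horn's recursion for eigenvalue inequalities. It applies equally to $H_3$, $H_4$ and infinite Coxeter groups.

**Theorem C (intertwiners).** *Let $A,A'$ be of Coxeter type, each coloured with $p$ colours, and let $J,J'$ be the periodic sequences. Let $P$ be a nonnegative $I'\times I$ matrix with $PA=A'P$, whose nonzero entries join indices of the same colour. Applying $P$ level by level gives*
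$$P\,B_J\subseteq B_{J'},\qquad P\,B_J(\lambda)\subseteq B_{J'}(P\lambda).$$

The map $P$ need not commute with the crystal operators, nor come from a diagram automorphism. We deduce the following.

- Joseph's crystal, for any Coxeter group, is stable under multiplication by the positive part of its coefficient ring. Its numerical evaluation spans the continuous crystal (Corollary D).
- Nonnegative integer intertwiners preserve the nonvanishing of tensor multiplicities. In particular, the Belkale–Kumar conjecture holds (Corollary E).
- Kanakubo's conjecture holds for every symmetrizable Kac–Moody algebra (Corollary F).

Theorems B and C are proved for periodic sequences only.

## 2. Proof of Theorem A

### 2.1. The operators

Fix $i$, and let $k,l$ denote positions of type $i$. Adding $t$ to $x_k$ raises $r_k$ by $t$, raises $r_l$ by $2t$ for $l<k$, and fixes $r_l$ for $l>k$. So (1) describes the following finite procedures.

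- The operator $f_i^t$ increases $x_k$ at the smallest $k$ with $r_k=\varepsilon_i$, by at most $r_k-\max_{l<k}r_l$. There is no bound if $k$ is the first position of type $i$. It repeats this until $t$ is used up.
- The operator $e_i^t$ decreases $x_k$ at the largest $k$ with $r_k=\varepsilon_i$, by at most $r_k-\max_{l>k}r_l$. It also repeats until $t$ is used up.

Each step of one procedure is undone by a step of the other. Hence $e_i^t$ and $f_i^t$ are mutually inverse, $\varepsilon_i(f_i^tx)=\varepsilon_i(x)+t$, and $e_i^tx=f_i^{\varepsilon_i(x)-t}E_ix$. By (1), the operators are continuous, piecewise linear and positively homogeneous in $(x,t)$. Also,
$$\text{if $x\ge0$ is supported in $[1,N]$, then $E_{i_N}x$ is supported in $[1,N-1]$.}\tag{2}$$

### 2.2. Unfolding to a tree

The next construction extends the Coxeter-plane embedding of [BBO] and the foldings of [K4]. Given $c$, define $[0]=0$, $[1]=1$ and $[k+1]=c[k]-[k-1]$.

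**Lemma 1.** *Let $A$ be of Coxeter type and let $i_0\in I$. There is a locally finite tree whose vertices $v$ have types $\pi(v)\in I$ and weights $h(v)>0$, with the following properties. Adjacent vertices have different types, some vertex $v_0$ has type $i_0$ and weight $1$, and*
$$\sum_{w\sim v,\ \pi(w)=j}h(w)=-a_{\pi(v)j}\,h(v)\qquad(j\ne\pi(v)).\tag{3}$$

*Proof.* Suppose $a_{ij}<0$, and take $c=\sqrt{a_{ij}a_{ji}}$. The *$(i,j)$-path* has vertices $w_1,w_2,\dots$ of types $i,j,i,\dots$. It has $m-1$ vertices if $c=2\cos(\pi/m)$, and is infinite if $c\ge2$. Give $w_k$ the weight $[k]$ for odd $k$, and $\sqrt{a_{ij}/a_{ji}}\,[k]$ for even $k$. These weights are positive. They satisfy (3) for the types $i,j$, since $[m]=0$ in the finite case.

Start with $v_0$ and proceed in rounds. Whenever a vertex $v$ of type $i$ has no neighbour of type $j$, and $a_{ij}<0$, attach a new $(i,j)$-path with $w_1=v$ and multiply its weights by $h(v)$. In the union of all rounds, each vertex of type $i$ lies on exactly one attached path with types $\{i,j\}$, for each such $j$. This gives (3). ∎

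### 2.3. Part (1)

Let $\Omega,\Omega',\Omega''$ be finite words in the operators $f_i^t$ and $E_i$. We claim:

- **(T1)** $\varepsilon_i(\Omega0)$ does not depend on $J$.
- **(T2)** All coordinates of $\Omega(\Omega'0+\Omega''0)$ are nonnegative.

*The simply laced case.* Suppose first that $A$ is the Cartan matrix of a finite simple graph and all parameters $t$ are integers. By [K2] (see also [NZ]), the elements $\Omega0$ are nonnegative and form a copy of $B(\infty)$. This gives (T1).

For (T2) we use the known fact that this copy is closed under addition (compare [Li]). We recall the reason. The Chevalley generators act as locally nilpotent derivations on the commutative domain $U(\mathfrak n)^*_{\rm gr}$. The $J$-string of a nonzero element records the successive maximal powers of these derivations that do not annihilate it. By the Leibniz rule, strings add under multiplication. By the properties of the upper global basis [K3], the set of strings is exactly the above copy of $B(\infty)$.

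By homogeneity, (T1) and (T2) hold for rational parameters. By continuity, they hold for real parameters.

*The general case.* Let $i_0$ be the index $i$ in (T1), or the type of the coordinate under consideration in (T2). Let $\Gamma$ be the ball of radius $R$ about $v_0$ in the tree of Lemma 1. Lift the computation to the Cartan matrix of $\Gamma$ as follows. Replace each letter $i$ of $J$ by a list of the vertices of type $i$, and replace
$$f_i^t\ \text{ by }\prod_{\pi(v)=i}f_v^{h(v)t},\qquad E_i\ \text{ by }\prod_{\pi(v)=i}E_v .$$
The orders do not matter, because vertices of one type are pairwise non-adjacent.

Say that a lifted element $\tilde x$ *agrees with $x$ at $v$* if $\tilde x_{k,v}=h(v)x_k$ whenever $i_k=\pi(v)$. Suppose that $v$ is at distance less than $R$ from $v_0$, and that agreement holds at $v$ and at its neighbours. Then (3) gives $\tilde r_{k,v}(\tilde x)=h(v)r_k(x)$. By (1), agreement at $v$ therefore survives the next operator.

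Thus each operator shrinks the radius of agreement by at most one, and addition preserves agreement. Choose $R$ larger than the total number of operators. Then (T1) and (T2) for $\Gamma$, read at $v_0$, give (T1) and (T2) for $A$.

*Normality and convexity.* Let $x=\Omega(\Omega'0+\Omega''0)$ be supported in $[1,N]$. By (T2) and (2), we have $E_{i_1}\cdots E_{i_N}x=0$. Undoing these operators shows that $x\in B_J$. Hence $B_J$ is upper normal and closed under addition. It is stable under positive scalars by homogeneity.

Moreover, $B_J\cap\mathbb R^N$ is the zero set of the piecewise linear map $E_{i_1}\cdots E_{i_N}$. So it is a finite union of polyhedral cones. Being convex, it is a polyhedral cone. It is rational if $A$ is rational.

*Independence of $J$.* Given $x=\Omega0\in B_J$, choose a word $\Theta$ in the $E_i$ with $\Theta x=0$. Let $x'=\Omega0$, computed in $X_{J'}$. By (T1), every operator in $\Theta\Omega$ moves the same amount for $J'$ as for $J$. So $|\Theta x'|=0$, and $\Theta x'=0$ by nonnegativity.

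Hence $x'$ is obtained from $0$ by undoing $\Theta$, with amounts determined by $x$. The map $x\mapsto x'$ is therefore well defined, and by symmetry it is bijective. It preserves $|\cdot|$ and the $\varepsilon_i$, and commutes with all the operators. This proves part (1).

### 2.4. Part (2)

Let $\bar I$ be a second copy of $I$, and put
$$\hat A=\begin{pmatrix}A&-\mathrm{Id}\\-\mathrm{Id}&2\,\mathrm{Id}\end{pmatrix}.$$
This matrix is again of Coxeter type. Let $\hat J$ list $I$, then $\bar I$, and then $J$ with infinitely many further copies of $\bar I$ inserted. Given $\lambda$ and $x$, let $\hat x$ equal $\lambda$ on the first copy of $\bar I$, equal $x$ on $J$, and vanish elsewhere.

**Lemma 2.** *We have $x\in B_J(\lambda)$ if and only if $\hat x\in B_{\hat J}(\hat A)$. The set $B_J(\lambda)$ is stable under the $e_i^t$, and $\varphi^\lambda_i\ge0$ on it.*

*Proof.* At the positions of $J$, the functions $r_k$ take the same values on $\hat x$ as on $x$. At the initial position of type $i$, the value is $\varepsilon_i(x)-\varphi_i^\lambda(x)$. So (1) gives two cases.

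- If $\varphi_i^\lambda(x)<0$, then $E_i\hat x$ has a negative coordinate.
- If $\varphi_i^\lambda(x)\ge0$, then $x\mapsto\hat x$ commutes with $e_i^t$, and with $f_i^t$ for $t\le\varphi_i^\lambda(x)$.

Since $\hat0=\prod_if_{\bar i}^{\lambda_i}0$, it follows that $x\in B_J(\lambda)$ implies $\hat x\in B_{\hat J}$.

Conversely, let $\hat x\in B_{\hat J}$. Upper normality excludes the first case. Hence $\varphi_i^\lambda(x)\ge0$ and $\widehat{e_i^tx}\in B_{\hat J}$ for all $i$. Since $\varphi_i^\lambda(E_ix)=\varphi^\lambda_i(x)+\varepsilon_i(x)$, the step from $E_ix$ back to $x$ is permitted in the definition of $B_J(\lambda)$. Now (2) and induction on the support give $x\in B_J(\lambda)$. ∎

So $B_J(\lambda)$ is a normal highest weight crystal. If $A$, $\lambda$ and $x$ are integral, all amounts in these arguments are integers. Hence, for a symmetrizable generalized Cartan matrix, the integer points of $B_J$ and $B_J(\lambda)$ are the usual crystals $B(\infty)$ and $B(\lambda)$; see [K1, K2, N].

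It remains to prove that the family is closed. The tensor product of [BBO] is Kashiwara's rule, written with real parameters. It splits the amount moved by an operator between the two factors of $b\otimes b'$. The splitting is a continuous, positively homogeneous function of that amount and of $\varphi_i(b)-\varepsilon_i(b')$.

Now interpret $f_i^t$ in a word $\Omega$ as $f_i^{\min(t,\varphi_i)}$. We claim:

- **(T3)** The functions $\varepsilon_i,\varphi_i$ take the same values on $\Omega(0\otimes0)\in B_J(\lambda)\otimes B_J(\mu)$ as on $\Omega0\in B_J(\lambda+\mu)$.

For a finite simple graph and integer data, this is the embedding $B(\lambda+\mu)\subset B(\lambda)\otimes B(\mu)$ of [K1]. It extends to real data by homogeneity and continuity. It extends to $A$ by the lifting argument of §2.3, with $\tilde\lambda_v=h(v)\lambda_{\pi(v)}$ and $\tilde\mu_v=h(v)\mu_{\pi(v)}$. Indeed, agreement at $v$ and its neighbours multiplies both $\varepsilon$ and $\varphi$ of each factor by $h(v)$.

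By (T3), a word $\Theta$ in the $E_i$ moves the same amounts on $\Omega0$ as on $\Omega(0\otimes0)$. It sends the first to $0$ exactly when it sends the second to $0\otimes0$. As in the proof of independence of $J$, the map $\Omega0\mapsto\Omega(0\otimes0)$ is then the required isomorphism.

### 2.5. Part (3)

The $f_i^t$ only increase coordinates. So it suffices to consider two indices violating the Coxeter condition, with $J$ alternating. Conjugating $A$ by a positive diagonal matrix only rescales the coordinates. We may therefore assume
$$a_{12}=a_{21}=-c,\qquad c=2\cos\theta,\qquad \frac{\pi}{m+1}<\theta<\frac\pi m,\qquad m\ge2 .$$
Then $[1],\dots,[m]>0$ and $[m+1]<0$. Suppose that $B_J$ is upper normal.

Put $\Lambda_j(x)=[j]x_j-[j-1]x_{j+1}$. For $1\le j\le m$, we claim that $\Lambda_j\ge0$ on the elements of $B_J$ supported in $[1,j+1]$. This is clear for $j=1$. For $j\ge2$, the element $x'=E_{i_{j+1}}x$ is supported in $[1,j]$. It has $x'_j=x_j$, and (1) gives
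$$x'_{j-1}\le x_{j-1}-\big(r_{j-1}(x)-r_{j+1}(x)\big)=cx_j-x_{j+1}.$$
Hence $0\le\Lambda_{j-1}(x')\le\Lambda_j(x)$, which proves the claim by induction.

Now let $z^j=(0,[1],\dots,[j],0,\dots)$. At all positions $k\le j$ with $k\equiv j\pmod 2$, we have $r_k(z^j)=-[j+1]$. So $z^1=f^1_{i_2}0$, and $z^{j+1}=f_{i_j}^{[j+1]}z^j$ for $j<m$. Thus $z^m\in B_J$.

But $E_{i_m}$ adds the negative number $[m+1]$ to the $m$-th coordinate of $z^m$ and changes nothing else. Therefore $\Lambda_m(E_{i_m}z^m)=[m][m+1]<0$, a contradiction. ∎

## 3. Proof of Theorem B

From now on sequences are periodic and we use levels. Let $\delta_{m,i}$ be the unit vector at level $m$ and index $i\in I_m$. For $t\ge 0$, we define two *moves* on elements supported on the levels $\ge a$. They take place at levels $m\ge a$.

- The *addition* $x\mapsto x+t\delta_{m,i}$ is allowed if $m<a+p$, or if $t\le-y_{m-p,i}(x)$.
- The *subtraction* $x\mapsto x-t\delta_{m,i}$ is allowed if $t\le y_{m,i}(x)$.

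By §2.1, each $f_i^t$ is a finite composition of allowed additions, and each $e_i^t$ is a finite composition of allowed subtractions. Applied to $u$, the moves correspond to the operations of [NZ] on linear forms. The point of the proof is that stability under the moves passes from $u$ to $x$.

Let $\mathcal C^N$ be the part of $\mathcal C_1$ supported on $[1,N]$. Let $\mathcal P^N$ be the set defined by the conditions of Theorem B. We prove the following stronger statement.

**Proposition 3.** *We have $\mathcal C^N=\mathcal P^N$, and this set is stable under all allowed moves at levels in $[1,N]$.*

*Proof.* We use induction on $N$, for all matrices of Coxeter type and all colourings at once. The case $N=0$ is trivial. Shifting the levels only rotates the colours. So, for $k\ge 1$, the induction hypothesis applies to $\mathcal C^\vee_{k-p+1}$ on the $N-k$ levels $[k-p+1,N-p]$.

Expanding the definitions gives
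$$\sum_lu_l\cdot y_l(x)=\sum_my^\vee_{m-p}(u)\cdot x_m .$$
For $u\in\mathcal K_k$, we have $y^\vee_{m-p}(u)=0$ for $m<k$, and $y^\vee_{k-p}(u)=u_k$. Hence
$$L_k(u,x)=\sum_{m>k}\zeta_m\cdot x_m,\qquad \zeta_m=-y^\vee_{m-p}(u).\tag{4}$$
In Steps 1 and 2, fix $x\in\mathcal P^N$, an integer $1\le k\le N-p$, and $u\in\mathcal K_k$ supported on $[k,N-p]$.

*Step 1: $\mathcal P^N$ is stable under allowed additions at levels $m\le N$.*

The addition of $t\delta_{m,i}$ can decrease $L_k(u,\cdot)$ only if $m>k$ and $\zeta_{m,i}=-s<0$. In that case $u'=u-s\delta_{m-p,i}$ is obtained from $u$ by an allowed subtraction. By induction, $u'\in\mathcal C^\vee_{k-p+1}$. In particular $u'\ge0$, so $m-p\ge k$ and $u'\in\mathcal K_k$.

Thus $m>p$, and our addition satisfies $t\le-y_{m-p,i}(x)$. Since $x_k\ge0$,
$$0\le L_k(u',x)\le L_k(u,x)+s\,y_{m-p,i}(x)\le L_k(u,x)-st=L_k(u,x+t\delta_{m,i}).$$

*Step 2: $\mathcal P^N$ is stable under allowed subtractions at levels $m\le N-p$ and at level $m=N$.*

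We have $y_{m,i}(x)\le x_{m,i}$. For $m=N$ this is an equality. For $m\le N-p$ it is the inequality $L_m(\delta_{m,i},x)\ge0$, where $\delta_{m,i}=f_i^10\in\mathcal K_m$. So nonnegativity is preserved.

The subtraction of $t\delta_{m,i}$ can decrease $L_k(u,\cdot)$ only if $m>k$ and $\zeta_{m,i}=s>0$. This excludes $m=N$, because $\zeta_N=-u_{N-p}\le0$. For $m\le N-p$, the element $u'=u+s\delta_{m,i}$ is obtained from $u$ by an allowed addition. By induction it lies in $\mathcal K_k$, and it is supported on $[k,N-p]$. Since $t\le y_{m,i}(x)$,
$$0\le L_k(u',x)=L_k(u,x)-s\,y_{m,i}(x)\le L_k(u,x)-st=L_k(u,x-t\delta_{m,i}).$$

*Step 3: $\mathcal C^N=\mathcal P^N$.*

Every element of $\mathcal C^N$ is obtained from $0$ by allowed additions, necessarily at levels $\le N$. So $\mathcal C^N\subseteq\mathcal P^N$ by Step 1.

Conversely, let $x\in\mathcal P^N$, and apply $E_i$ for all $i\in I_N$. This uses allowed subtractions at levels $m\le N$ with $m\equiv N\pmod p$. By Step 2, the result $x'$ lies in $\mathcal P^N$. It has $x'_N=0$, so $x'\in\mathcal P^{N-1}=\mathcal C^{N-1}$. Undoing the $E_i$ gives $x\in\mathcal C^N$.

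*Step 4: subtractions at the remaining levels $N-p<m<N$.*

Let $x\in\mathcal C^N$ and $0<t\le y_{m,i}(x)$. Here $y_{m,i}(x)=r_{m,i}(x)$, and the later functions $r_{l,i}$ vanish on $x$. Put $s=\varepsilon_i(x)-r_{m,i}(x)$ and $x'=e_i^sx$. By (1), $x'$ differs from $x$ only at levels below $m$, and
$$e_i^{s+t}x=x'-t\delta_{m,i}.$$
This element lies in $\mathcal C^N$ by upper normality (Theorem A).

Now $x=f_i^sx'$ is obtained from $x'$ by allowed additions at levels $l<m$. Whether an addition at level $l$ is allowed depends only on the coordinates at levels $\le l$. So the same additions are allowed starting from $x'-t\delta_{m,i}$. By Steps 1 and 3, their result $x-t\delta_{m,i}$ lies in $\mathcal C^N$. ∎

Since $N$ may be enlarged, we have $L_k(u,x)\ge0$ for all $k\ge1$, all $u\in\mathcal K_k$ and all $x\in B_J$.

## 4. Proof of Theorem C

We show by induction on $N$, for all $A,A',P$ and all colourings at once, that $P$ maps $\mathcal C^N(A)$ into $\mathcal C^N(A')$.

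Let $x\in\mathcal C^N(A)$. Then $Px\ge0$. Let $k\ge1$, and let $u\in\mathcal K_k(A')$ be supported on $[k,N-p]$. The matrix $P^T$ is nonnegative, preserves colours, and satisfies $P^TA'^T=A^TP^T$. The induction hypothesis on the levels $[k-p+1,N-p]$ gives $P^Tu\in\mathcal K_k(A)$. Since $y'_l(Px)=Py_l(x)$, we obtain
$$L'_k(u,Px)=L_k(P^Tu,x)\ge0 .$$
By Theorem B, $Px\in\mathcal C^N(A')$.

For the second assertion, give $\bar I$ and $\bar I'$ the new colour $p+1$. The resulting periodic sequences have the form required in Lemma 2. The matrix $P\oplus P$ intertwines $\hat A$ and $\hat A'$. It sends the element $\hat x$ attached to $(\lambda,x)$ to the element attached to $(P\lambda,Px)$. So the first assertion and Lemma 2 give the result. ∎

## 5. Joseph's crystals

Let $U_0=1$, $U_1=z$ and $U_{k+1}=zU_k-U_{k-1}$. For $m\ge3$, define a ring $M_m$ with a basis as follows.

- If $m=2n+1$, take Joseph's ring $\mathbb Z[z]/(U_n-U_{n-1})$, with basis $U_0,\dots,U_{n-1}$.
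- If $m$ is even, take $\mathbb Z[z]/(U_{m-1})$, with basis $U_0,\dots,U_{m-2}$.

The structure constants are nonnegative by the truncated Clebsch–Gordan rule; for odd $m$ one also uses $U_k=U_{m-2-k}$. Write $z_m$ for the class of $z$. Multiplication by $z_m$ is the adjacency matrix of a path, with a loop at one end if $m$ is odd. In particular it is symmetric.

Let $(W,S)$ be a Coxeter system of finite rank, and put $A=(-2\cos(\pi/m_{st}))$. Let $M$ be the tensor product of the $M_m$ over the distinct finite labels $m\ge3$, with the product basis $\mathcal G$. Put $M_+=\mathbb N\mathcal G$. The homomorphism $\mathrm{ev}:M\to\mathbb R$ given by $z_m\mapsto2\cos(\pi/m)$ is positive on $\mathcal G$.

Lift $A$ to $M$ by taking the entries $2$, $0$, $-z_m$, $-2$ for $m_{st}=1,2,m,\infty$ respectively. Joseph's construction [J, 3.5, 3.8] computes $r_k$ in $M$ and applies Kashiwara's rule to each $\mathcal G$-coordinate. Call the resulting set of $M_+$-valued sequences $B^M_J$.

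Replace each entry of the lifted matrix by its multiplication matrix. This gives a symmetric generalized Cartan matrix $\tilde A$ indexed by $S\times\mathcal G$. Joseph's rule is then exactly Kashiwara's rule for $\tilde A$. So $B_J^M$ is the set of integer points of $B_J(\tilde A)$, where each letter $s$ of $J$ is replaced by a list of $\{s\}\times\mathcal G$. For $I_2(2n+1)$ the type of $\tilde A$ is $A_{2n}$, which is [J, 7.7]. For $H_3$ and $H_4$ the types are $D_6$ and $E_8$.

**Corollary D.** *For every Coxeter system of finite rank and every periodic $J$:*

1. *$B^M_J$ consists of the integer solutions of the inequalities of Theorem B for $\tilde A$.*
2. *$B_J^M$ is closed under addition and under multiplication by every element of $M_+$.*
3. *The map $\mathrm{ev}$ sends $B^M_J$ into $B_J(A)$, and the image spans $B_J(A)$ as a convex cone.*

*Proof.* Give $(s,g)\in S\times\mathcal G$ the colour of $s$. Part (1) is Theorem B. Closure under addition follows from Theorem A. Since $M$ is commutative, multiplication by an element of $M_+$ is a nonnegative, colour-preserving integer matrix commuting with $\tilde A$. So Theorem C gives (2).

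Let $P$ be the matrix of $\mathrm{ev}:M^S\to\mathbb R^S$. Then $P\tilde A=AP$. Since $A$ and $\tilde A$ are symmetric, also $P^TA=\tilde AP^T$. Moreover, $PP^T$ is a positive scalar. Applying Theorem C to $P$ and $P^T$ gives $P\,B_J(\tilde A)=B_J(A)$. Finally, the truncations of $B_J(\tilde A)$ are rational polyhedral cones, so they are spanned by their integer points. ∎

**Example.** For the pentagonal crystal, $M=\mathbb Z[g]$ with $g$ the golden section. Part (2) says that the crystal is stable under $x\mapsto gx$.

The elements of $\mathcal K_1$ supported on $[1,2]$ are given by $u_1\ge0$ and $0\le u_2\le gu_1$, coordinatewise. Write $gx_2-x_3=a+bg$ and $gx_3-x_2-x_4=c+dg$. The pairs
$$(u_1,u_2)=(1,0),\ (g,0),\ (1,g),\ (g,1),\ (g,g),\ (g,1+g)$$
give
$$a,\ b,\ a+d,\ b+c,\ b+d,\ b+c+d\ \ge0 .$$
These are exactly the inequalities (ii) and (iii) of [J, Proposition 5.4].

## 6. Tensor products

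For a symmetrizable generalized Cartan matrix $A$, write dominant integral weights by their Dynkin labels. For $\gamma\in\mathbb N^I$, let $m_A(\lambda,\mu;\gamma)$ be the multiplicity of $V(\lambda+\mu-\sum_i\gamma_i\alpha_i)$ in $V(\lambda)\otimes V(\mu)$.

**Corollary E.** *Let $A,A'$ be symmetrizable generalized Cartan matrices, and let $P$ be a nonnegative integer matrix with $PA=A'P$.*

1. *Suppose that $P$ preserves some colourings of $A$ and $A'$. Then $m_A(\lambda,\mu;\gamma)\ne0$ implies $m_{A'}(P\lambda,P\mu;P\gamma)\ne0$. If $P$ is also injective, then*
$$m_A(\lambda,\mu;\gamma)\le m_{A'}(P\lambda,P\mu;P\gamma).$$
2. *Suppose that $A,A'$ are of finite type, with no assumption on colours. If $\bigotimes_{j=1}^sV(\lambda^j)$ has a nonzero invariant, then so does $\bigotimes_{j=1}^sV(P\lambda^j)$.*
3. *(The Belkale–Kumar conjecture.) Let $G$ be a simply connected complex semisimple group, $\sigma$ a diagram automorphism, and $K=G^\sigma$. If $\bigotimes_jV_G(\lambda^j)$ has a nonzero $G$-invariant, then $\bigotimes_jV_K(\lambda^j_K)$ has a nonzero $K$-invariant. Here $\lambda_K$ is the restriction of $\lambda$ to the maximal torus of $K$.*

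*Proof.* (1) By the tensor product rule [K1], $m_A(\lambda,\mu;\gamma)$ counts the integer points $x\in B_J(\lambda)$ with $|x|=\gamma$ and $\varepsilon_i(x)\le\mu_i$ for all $i$. The last condition says that $r_k(x)\le\mu|_{I_k}$ at every level $k\ge1$. We have $r'_k(Px)=Pr_k(x)$ and $|Px|=P|x|$. Together with Theorem C, this shows that $x\mapsto Px$ maps the set counted for $A$ into the set counted for $A'$.

(2) Colour each Dynkin diagram with two colours. Write $P=P_0+P_1$, where $P_0$ preserves colours and $P_1$ reverses them. The matrices $2-A$ and $2-A'$ reverse colours, so $P_0$ and $P_1$ are each intertwiners. Part (1) applies to both, after exchanging the colours of $A'$ in the case of $P_1$.

For $Q=P_0$ or $Q=P_1$, we have $Q(\lambda+\mu-A\gamma)=Q\lambda+Q\mu-A'Q\gamma$. Hence $V(\nu)\subset V(\lambda)\otimes V(\mu)$ implies $V(Q\nu)\subset V(Q\lambda)\otimes V(Q\mu)$. Induction on the number of factors proves (2) for $Q$. The tuples of weights admitting a nonzero invariant form a semigroup, by the Borel–Weil theorem. So (2) holds for $P_0+P_1$.

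(3) Suppose first that $G$ is simple and that no $\sigma$-orbit contains two adjacent vertices. The simple coroots of $K$ are the orbit sums $\sum_{i\in\eta}\alpha_i^\vee$. Its simple roots are the restrictions of the $\alpha_j$. Put $P_{\eta i}=1$ for $i\in\eta$, and $P_{\eta i}=0$ otherwise. Then $\lambda_K=P\lambda$, and the Cartan matrix $A'$ of $K$ satisfies
$$(A'P)_{\eta j}=\sum_{i\in\eta}a_{ij}=(PA)_{\eta j}.$$
So (2) applies. This covers the pairs $(A_{2n-1},C_n)$, $(D_{n+1},B_n)$, $(D_4,G_2)$ and $(E_6,F_4)$. The only other simple case is $SO(2n+1)\subset SL(2n+1)$, where the assertion is a theorem of [BK].

In general, $K$ is a product of fixed groups of simple factors, each embedded diagonally along a $\sigma$-orbit of factors. The restricted weights add along each orbit. The semigroup property then reduces the assertion to the simple case. ∎

**Example.** Multiplication by $g$ is injective on the weight lattices $\mathbb Z[g]^2$ of $A_4$ and $\mathbb Z[g]^4$ of $E_8$. So the tensor multiplicities of $\mathfrak{sl}_5$ and of $E_8$ satisfy
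$$c_{\lambda,\mu}^{\nu}\le c_{g\lambda,\,g\mu}^{g\nu}.$$
For $\mathfrak{sl}_5$, in Dynkin labels, $g\lambda=(\lambda_3,\ \lambda_2+\lambda_4,\ \lambda_1+\lambda_3,\ \lambda_2)$.

## 7. Kanakubo's conjecture

Let $A$ be a symmetrizable generalized Cartan matrix. A sequence is *adapted* if any two indices $i,j$ with $a_{ij}<0$ alternate in it. The functions $r_k$ do not depend on the relative order of orthogonal letters. So, after labelling positions by letter and occurrence number, an adapted sequence gives the same crystal as the periodic sequence that repeats $I$ in order of first occurrence. We therefore take $p=|I|$, with one index at each level.

Identify Laurent monomials with linear forms $\phi=\sum_m\zeta_mx_m$. Let $\mathcal M_k$ be the monomial crystal for $A^T$ generated by $x_k$, as in [Kan, §3]. It realizes the fundamental crystal with index $i_k$ of the Langlands dual algebra. We use three immediate properties of the monomial operators [Kan, Lemma 3.2].

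- If $\tilde f_i\phi$ is defined, it equals $\phi-y_m$ for some $m$ with $\zeta_m>0$.
- If $\tilde e_i\phi$ is defined, it equals $\phi+y_{m-p}$ for some $m$ with $\zeta_m<0$.
- If the last nonzero coefficient $\zeta_m$ is negative, then $\tilde e_{i_m}\phi$ is defined.

**Corollary F (Kanakubo's conjecture).** *A finitely supported integer sequence $x$ lies in $B_J$ if and only if $\phi(x)\ge0$ for all $\phi\in\bigcup_{k\ge1}\mathcal M_k$.*

*Proof.* Let $\mathcal U_k$ be the set of integer points $u\in\mathcal K_k$ with $u_k\le1$. Put
$$\phi_u=x_k-\sum_lu_ly_l=(1-u_k)x_k+L_k(u,\cdot).$$
The coefficients $\zeta_m$ of $\phi_u$ vanish for $m<k$, equal $1-u_k\ge0$ for $m=k$, and are given by (4) for $m>k$. Proposition 3 for $A^T$ therefore gives
$$\zeta_m>0\ \Rightarrow\ u+\delta_m\in\mathcal U_k,\qquad\quad \zeta_m<0\ \Rightarrow\ u-\delta_{m-p}\in\mathcal U_k.\tag{5}$$
So the set $\{\phi_u:u\in\mathcal U_k\}$ is stable under the monomial operators.

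If $u\ne0$ has last nonzero coordinate $u_l$, then the last nonzero coefficient of $\phi_u$ is $\zeta_{l+p}=-u_l<0$. So some $\tilde e_i$ applies, and it lowers $\sum_l u_l$. Thus every $\phi_u$ can be raised to $\phi_0=x_k$, and
$$\mathcal M_k=\{\phi_u:u\in\mathcal U_k\}.$$
Theorem B now shows that these forms are nonnegative on $B_J$.

For the converse we follow the argument of [NZ]. Suppose that $x\ne0$ satisfies all the inequalities. Then $x\ge0$, so $\varepsilon_i(x)\ge1$ for some $i$. We have $e_i^1x=x-\delta_m$ for some $m$ with $y_m(x)\ge1$.

Let $\phi\in\mathcal M_k$ have coefficient $s$ at $m$. If $s\le0$, then $\phi(x-\delta_m)\ge\phi(x)\ge0$. If $s>0$, then applying (5) $s$ times gives $\phi-sy_m\in\mathcal M_k$, and so
$$\phi(x-\delta_m)=\phi(x)-s\ge(\phi-sy_m)(x)\ge0 .$$
Hence $e_i^1x$ satisfies all the inequalities. By induction on $\sum_kx_k$, it lies in $B_J$. Therefore $x=f_i^1e_i^1x\in B_J$. ∎
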